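\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\title[Piecewise linear stability]{Piecewise linear stability of manifolds with a lower curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dis}{dis}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TOP}{\mathrm{TOP}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1.}}

\begin{document}

\begin{abstract}
We prove that Perelman's stability theorem for noncollapsing sequences of closed Riemannian manifolds with a lower sectional curvature bound holds in the piecewise linear category, in every dimension other than four.
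In dimensions five and six it therefore holds in the smooth category.
The main step shows that, in all dimensions at least five, the stability homeomorphisms can be made diffeomorphisms outside any given neighborhood of a closed subset of codimension four in the limit space.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

The starting point of this paper is the theorem of Fujioka, Mitsuishi, and Yamaguchi \cite{FMY} that nearby members of a noncollapsed class of Alexandrov spaces are homotopy equivalent with uniform Lipschitz constants.
The general problem behind it is to decide how much structure survives a small Gromov--Hausdorff perturbation under a lower curvature bound.
By Perelman's stability theorem (\cite{Per}, \cite{K}), the topological type survives.
For Riemannian manifolds one would like to know whether the smooth type does too.
This is the \textit{diffeomorphism stability question} (\cite{GW}, \cite{PW:three}, \cite[Question 1.9]{W}).
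Kapovitch \cite[\S1]{K} also asked a weaker question: are the terms of a noncollapsing convergent sequence of manifolds eventually DC homeomorphic, that is, homeomorphic by maps whose coordinates are locally differences of concave functions?

For $n\in\mathbb N$ and $D,v>0$, we write
\[\mathcal M(n,D,v)\]
for the class of closed connected Riemannian $n$-manifolds of sectional curvature $\ge-1$, diameter $\le D$, and volume $\ge v$.
A smooth manifold always carries the piecewise linear (PL) structure given by a smooth triangulation.

\begin{thm}\label{thm:main}
Let $n\neq4$.
Given $D,v,\eta>0$, there is $\epsilon>0$ with the following property:
every $\epsilon$-approximation $M\to M'$ between members of $\mathcal M(n,D,v)$ is $\eta$-close to a PL homeomorphism.
If $n\le6$, it is $\eta$-close to a diffeomorphism.
\end{thm}

A PL homeomorphism of smooth triangulations is piecewise smooth, and hence DC.
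We thus obtain

\begin{cor}\label{cor:main}
Let $M_i$ be a Gromov--Hausdorff convergent sequence in $\mathcal M(n,D,v)$, where $n\neq4$.
Then all but finitely many $M_i$ are PL homeomorphic, and in particular DC homeomorphic, to each other.
If $n=5$ or $6$, they are diffeomorphic.
\end{cor}

Diffeomorphism stability was known when all points of the limit are almost regular (\cite{Y}, \cite{KMS}).
Pro and Wilhelm proved it when the singularities of the limit lie along Riemannian manifolds of codimension at most three \cite{PW:three}, and they treated dimension four in \cite{PW:four}.
Flower \cite{F} recently obtained a version for Reifenberg limits under a lower $\mathrm{PIC}_2$ bound.
For $n\ge5$ and an arbitrary limit space, we know of no earlier result that controls the PL type.

Theorem \ref{thm:main} does not follow from topological stability, nor from the existence of bi-Lipschitz homeomorphisms, since Lipschitz structures are unique in these dimensions \cite{S}.
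For example, the four smooth homotopy real projective $5$-spaces form only two homeomorphism classes, and each has a metric of nonnegative curvature \cite{GZ}.
By Corollary \ref{cor:main}, no two of them can approach the same limit without collapsing.
The smooth finiteness theorem of Grove, Petersen, and Wu \cite{GPW} bounds the number of smooth types in $\mathcal M(n,D,v)$, but does not separate them in this way.

\subsection{Strategy}

We deduce Theorem \ref{thm:main} from a statement in the smooth category.
Let
\[\mathcal R_M(\delta,\ell)\]
be the open set of points of $M$ that have an $(n-3,\delta)$-strainer of length $>\ell$ (see Section \ref{sec:pre}).
We stress that only $n-3$ pairs of points are required, whereas the almost isometry in \cite[Theorem 1.5]{FMY} requires $n$.

\begin{thm}\label{thm:smooth}
For $n\ge5$ and $D,v>0$, there is $\delta>0$ with the following property.
Given $\ell,\eta>0$, there is $\epsilon>0$ such that every $\epsilon$-approximation $M\to M'$ between members of $\mathcal M(n,D,v)$ is $\eta$-close to a homeomorphism that maps $\mathcal R_M(\delta,\ell)$ diffeomorphically onto its image.
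\end{thm}

In a limit space, the points without an $(n-3,\delta)$-strainer form a closed set of dimension at most $n-4$.
The only obstruction to making a homeomorphism PL lies in $H^3(M;\Z_2)$, and a set of codimension four cannot support it.
This is how Theorem \ref{thm:main} follows.

That the Smale conjecture should dispose of singularities of codimension at most three is an idea of Pro and Wilhelm \cite{PW:three}.
The difficulty for a general limit is that the singular set need not be a manifold, or even be nowhere dense, and the submersions defined by different strainers do not fit together.
We never make them fit together.
By the smoothing theory of Kirby and Siebenmann \cite{KS}, it is enough to linearize the germs of a homeomorphism $h:M\to M'$ continuously in the base point $x$.
So each $x$ may use its own submersion.

The proof has three parts.
First, a spectral gap argument gives continuous families of local submersions on $M$ and $M'$, indexed by $x$, whose fibers have dimension at most three.
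Their rank varies, but those of different ranks are nested.
Second, we deform the germs of $h$ to germs that respect these submersions.
Here we use Perelman's theorem with parameters, and proceed over skeleta as in the selection arguments of Dyer and Hamstrom \cite{DH}.
Third, such germs can be linearized because $\TOP(m)\simeq\Or(m)$ for $m\le3$.

\subsection{Consequences for limit spaces}

The theorems also give the limit a canonical PL structure, and they locate the possible changes of smooth structure in higher dimensions.

\begin{cor}\label{cor:limit}
Let $n\ge5$ and suppose that $M_i\in\mathcal M(n,D,v)$ converges to $X$.
\begin{enumerate}
\item There is a PL structure on $X$, unique up to isotopy, with the following property: if closed $n$-manifolds $N_i$ with a common lower curvature bound converge to $X$, then the approximations $X\to N_i$ are $o(1)$-close to PL homeomorphisms.
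\item If every tangent cone of $X$ splits off $\R^{n-3}$, then $M_i$ and $M_j$ are diffeomorphic for all large $i,j$.
\item If this splitting holds outside a finite set, or if $n=7$, then for all large $i,j$ the manifold $M_j$ is diffeomorphic to the connected sum of $M_i$ with a homotopy sphere.
\end{enumerate}
\end{cor}

Part (2) removes the regularity assumption on the singular set from the theorem of \cite{PW:three}, for $n\ge5$.
Noncollapsing cannot be dropped from the existence of a PL structure in (1), since Ge and Qian \cite{GQ} have constructed collapsed limits that are topological manifolds with nonzero Kirby--Siebenmann class.

\begin{rem}
We prove nothing new in dimension four, and for $n\ge7$ we do not decide diffeomorphism stability for general limits.
The constants come from compactness arguments and are not explicit.
No uniform Lipschitz bound is claimed for our homeomorphisms.
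\end{rem}

\step{Organization}
Section \ref{sec:pre} collects the results we quote.
Section \ref{sec:fib} studies embeddings that respect one pair of submersions.
The families of submersions are constructed in Section \ref{sec:split}.
In Section \ref{sec:lin} we combine the two to prove the key Theorem \ref{thm:key}.
The results stated above are derived from it in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:pre}

Our reference for Alexandrov spaces is \cite{BGP}.

\subsection{Notation}

We write $|xy|$ for distances, $B(p,r)$ for open balls, $\dist_A$ for the distance from a set, and $\tilde\angle$ for comparison angles.
The set of directions at $x$ of shortest paths to $A$ is $\Uparrow_x^A$.
The \textit{distortion} of a map $h$ is
\[\dis h:=\sup_{x,y}\bigl||h(x)h(y)|-|xy|\bigr|.\]
An \textit{$\epsilon$-approximation} has distortion $<\epsilon$ and $\epsilon$-dense image.
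The symbol $o(1)$ stands for a quantity tending to zero as $i\to\infty$.

An \textit{embedding} is always an open topological embedding.
A family of maps is \textit{continuous} if it is jointly continuous in the parameter and the point.
If an embedding of $B(p,R)$ is close to a fine approximation, then its image contains the corresponding ball of slightly smaller radius.
Indeed, the latter ball is connected, meets the image, and misses its frontier.
We use this without comment when we invert embeddings.

\subsection{Strainers}

A \textit{$(k,\delta)$-strainer of length $>\ell$} at $x$ consists of $k$ pairs of points $(a_i,b_i)$, all at distance $>\ell$ from $x$, such that $\tilde\angle a_ixb_i>\pi-\delta$ and
\[\tilde\angle a_ixa_j,\ \tilde\angle a_ixb_j,\ \tilde\angle b_ixb_j>\pi/2-\delta\qquad(i\neq j).\]
If the tangent cone at $x$ splits off $\R^k$, then $x$ has a $(k,\delta)$-strainer for every $\delta>0$.

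For an $n$-dimensional Alexandrov space $X$, let $S_\delta(X)$ be the closed set of points with no $(n-3,\delta)$-strainer.
By \cite[10.6]{BGP}, its Hausdorff dimension satisfies
\begin{equation}\label{eq:dim}
\dim_HS_\delta(X)\le n-4.
\end{equation}
Suppose that $\theta_i:X\to M_i$ are $o(1)$-approximations and $C\subset X\setminus S_\delta(X)$ is compact.
The inequalities defining a strainer are strict, so a finite covering argument gives $0<\ell\le1$ with
\begin{equation}\label{eq:lift}
\theta_i(C)\subset\mathcal R_{M_i}(\delta,\ell)\quad\text{for all large }i.
\end{equation}

\subsection{Stability and deformation of embeddings}

We need Perelman's theorem in the form that respects distance functions.
It is a local statement; see \cite{Per}, and \cite[7.8, 7.9]{K} together with the gluing theorems of \cite[\S4]{K}.

\begin{thm}[Perelman]\label{thm:per}
Let $(X_i,p_i)\to(X,p)$ be $n$-dimensional Alexandrov spaces with a common lower curvature bound, with approximations $\vartheta_i$ from $X$ to $X_i$.
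Let $A_a^i\to A_a$ be compact subsets, where $1\le a\le k$ and $k\ge0$.
Let $V\subset X$ be a bounded open set such that, at each $x\in\bar V$,
\begin{enumerate}
\item $x\notin A_a$ and $\angle(\Uparrow_x^{A_a},\Uparrow_x^{A_b})>\pi/2$ for $a\neq b$;
\item some direction makes an angle $>\pi/2$ with every $\Uparrow_x^{A_a}$.
\end{enumerate}
Then for large $i$ there are embeddings $\theta_i:V\to X_i$ that are $o(1)$-close to $\vartheta_i$ and satisfy $\dist_{A_a^i}\circ\,\theta_i=\dist_{A_a}$ for all $a$.
\end{thm}

For compact $X$, the case $k=0$, $V=X$ gives homeomorphisms.
Since $\mathcal M(n,D,v)$ is precompact and its limits have dimension $n$, this has the following uniform version.

\begin{cor}\label{cor:per}
Given $n,D,v,\eta$, there is $\epsilon>0$ such that every $\epsilon$-approximation between members of $\mathcal M(n,D,v)$ is $\eta$-close to a homeomorphism $h$ with $\dis h<\eta$.
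\end{cor}

\begin{thm}[Edwards--Kirby {\cite[5.1]{EK}}]\label{thm:EK}
Let $Y$ be a topological manifold without boundary, $U\subset Y$ open, and $C\subset U$ compact.
Give the space $\mathcal E$ of embeddings $U\to Y$ the compact-open topology.
Then some neighborhood of the inclusion admits a deformation in $\mathcal E$, fixing the inclusion, into the set of embeddings equal to the identity on $C$.
\end{thm}

By continuity, embeddings very close to the inclusion stay close to it on $C$ throughout this deformation.

\subsection{Smoothing theory}

Let $h:M\to M'$ be a homeomorphism of closed smooth $n$-manifolds, where $n\ge5$.
The tangent microbundle of $M$ has two vector bundle structures, its own and the one pulled back by $h$.
Their stable difference is a class
\[\sigma(h)\in[M,\TOP/\Or].\]
Its image $\kappa(h)\in[M,\TOP/\PL]=H^3(M;\Z_2)$ is the \textit{Casson--Sullivan invariant}.

\begin{thm}[{\cite[Essays I, IV, V]{KS}}]\label{thm:KS}
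Let $h$ be as above.
\begin{enumerate}
\item If $\sigma(h)$ vanishes on an open set $U$, then $h$ is a uniform limit of homeomorphisms that map $U$ diffeomorphically onto $h(U)$.
\item If $\kappa(h)=0$, then $h$ is a uniform limit of PL homeomorphisms.
\item The homotopy fiber $\PL/\Or$ of $\TOP/\Or\to\TOP/\PL$ is $6$-connected.
\end{enumerate}
\end{thm}

Here (1) and (2) combine the classification theorem with the fact that concordant structures are isotopic by arbitrarily small isotopies.
In (1), the isotopy of $U$ is taken to shrink to zero at the frontier, and is extended by the identity.

Let $K\subset M$ be a compact polyhedron.
A \textit{germ family} over $K$ is the germ, along the diagonal in $K\times M$, of a continuous family of embeddings $\phi_x$ of neighborhoods of $x\in K$ into $M'$.
It is \textit{smooth} if the $\phi_x$ are diffeomorphisms onto their images and depend continuously on $x$ in the $C^\infty$ topology.
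Taking $\phi_x=h$ for all $x$ gives the germ family of $h$.

\begin{lem}\label{lem:germ}
If the germ family of $h$ over $K$ is homotopic to a smooth germ family, then $\sigma(h)|_K=0$.
\end{lem}

\begin{proof}
A germ family is a map of tangent microbundles covering $x\mapsto\phi_x(x)$.
Homotopic maps pull back concordant vector bundle structures.
A smooth family is homotopic to its differential, by rescaling in exponential coordinates, so it pulls back a structure concordant to that of $TM$.
\end{proof}

The number three enters only through the next lemma.

\begin{lem}\label{lem:three}
Let $m\le3$ and let $\Delta$ be a closed cell.
Let $\Phi_s$, $s\in\Delta$, be a continuous family of germs at $0$ of embeddings of $\R^k\times\R^m$ into itself that fix $0$ and preserve the projection to $\R^k$.
If the family is smooth over $\partial\Delta$, then it is homotopic relative to $\partial\Delta$, through families of the same kind, to a smooth family.
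\end{lem}

\begin{proof}
We must show that the pair consisting of all such germs and of the smooth ones has trivial relative homotopy.
Write a germ as $(w,z)\mapsto(w,H(w,z))$.
The deformation $(w,H(tw,z))$, $0\le t\le1$, consists of germs of the same kind and preserves smoothness.
It reduces the problem to the case $k=0$.
The smooth germs then have the homotopy type of $\Or(m)$, and by Kister's theorem \cite{Ki} the topological germs have the homotopy type of $\TOP(m)$.
The inclusion $\Or(m)\to\TOP(m)$ is a homotopy equivalence for $m\le3$; see \cite[Essay V, \S5]{KS} and, for $m=3$, \cite{H}.
\end{proof}

\section{Fibered embeddings}\label{sec:fib}

In this section we fix $n\ge5$, $D$, and $v$.
We show that small embeddings respecting a pair of almost affine submersions exist, and that spheres of such embeddings can be filled in.
The first lemma lets us exchange one submersion for a nearby one.

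\begin{lem}\label{lem:moser}
Let $M$ be a complete Riemannian $n$-manifold and $f:B(p,R+2)\to\R^k$ a smooth map with $\|df\,df^*-1\|\le1/10$.
Let $g$ be a locally Lipschitz map on the same ball such that $|g-f|\le\tau$, where $0<\tau\le1/10$, and $\|dg-df\|\le1/10$ almost everywhere.
Then there is an embedding $\psi:B(p,R)\to M$ that moves points by at most $3\tau$ and satisfies
\[f\circ\psi=g.\]
For smooth $g$, one can choose $\psi$ to depend continuously on $g$ in the $C^\infty$ topology.
\end{lem}

\begin{proof}
\step{Step 1}
Suppose that $g$ is smooth and $\|dg-df\|\le1/5$.
We use Moser's method.
The singular values of $df_t$, where $f_t=g+t(f-g)$, exceed $1/2$.
Hence the vector field
\[V_t=df_t^*(df_t\,df_t^*)^{-1}(g-f)\]
has norm at most $2|g-f|$.
Its flow $\psi_t$ satisfies $\frac d{dt}(f_t\circ\psi_t)=0$, so we take $\psi=\psi_1$.

\step{Step 2}
In general, cover $\bar B(p,R+1)$ by finitely many small coordinate balls with $1.1$-bi-Lipschitz charts of the form $(f,z)$, where $z$ takes values in $\R^{n-k}$.
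Choose smooth functions $\chi_1,\dots,\chi_m\ge0$, compactly supported in these balls, whose sum is at most $1$ and equals $1$ on $\bar B(p,R+1)$.
Mollifying, we find smooth $\tilde g$ arbitrarily $C^0$-close to $g$ on these balls, with $\|d\tilde g-df\|\le1/9$.
Put
\[g_l=g+(\chi_1+\dots+\chi_l)(\tilde g-g),\qquad 0\le l\le m.\]
If $\tilde g$ is close enough to $g$, then $\|dg_l-df\|\le1/8$ almost everywhere.

In the $l$-th chart, both $(g_{l-1},z)$ and $(g_l,z)$ differ from the identity by a $1/2$-Lipschitz map, so both are embeddings.
They agree outside a compact subset of the coordinate ball and therefore have the same image.
Thus $(g_l,z)^{-1}\circ(g_{l-1},z)$ extends by the identity to a homeomorphism $\psi^l$ with $g_l\circ\psi^l=g_{l-1}$.
The composition $\psi^m\circ\dots\circ\psi^1$ is as close to the identity as we wish, and $\tilde g\circ\psi^m\circ\dots\circ\psi^1=g$ on $B(p,R)$.
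Follow it by the embedding that Step 1 gives for $\tilde g$.
\end{proof}

\begin{dfn}
Let $E$ be a Euclidean vector space, possibly zero.
A smooth map $f$ from an open subset of a Riemannian manifold to $E$ is \textit{$\mu$-split} if
\begin{enumerate}
\item $\|df\,df^*-1_E\|\le\mu$ at every point;
\item along any unit-speed shortest path $\gamma$ in the domain, any two values of $(f\circ\gamma)'$ differ by at most $\mu$.
\end{enumerate}
\end{dfn}

\begin{dfn}
Let $M$ and $M'$ be obtained from members of $\mathcal M(n,D,v)$ by multiplying distances by a common factor $\ge1/\mu$.
Let $h:M\to M'$ be a homeomorphism with $\dis h\le\mu$.
A \textit{$\mu$-pair centered at $p\in M$} consists of $\mu$-split maps
\[f:B(p,1/\mu)\to E,\qquad f':B(h(p),1/\mu)\to E\]
such that $f(p)=0$ and $|f'\circ h-f|\le\mu$ wherever this is defined.
An embedding $\phi$ of a subset of $B(p,1/\mu)$ into $M'$ is \textit{fibered} if $f'\circ\phi=f$, and \textit{$\eta$-small} if $|\phi(y)h(y)|<\eta$ for all $y$.
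\end{dfn}

\begin{prop}\label{prop:fib}
Given $R\ge1$ and $\eta>0$, there is $\mu>0$ such that the following holds for every $\mu$-pair centered at $p$ and every closed cell $\Delta$.
If $\phi_s$, $s\in\partial\Delta$, is a continuous family of $\mu$-small fibered embeddings of $B(p,4R)$, then their restrictions to $B(p,R)$ extend to a continuous family of $\eta$-small fibered embeddings over $\Delta$.
\end{prop}

When $\Delta$ is a point, the assertion is that an $\eta$-small fibered embedding of $B(p,R)$ exists.

\begin{proof}
We may assume $\eta\le1$.
Suppose that the statement fails for $\mu_i$-pairs $(f_i,f_i')$ centered at $p_i$, with homeomorphisms $h_i:M_i\to M_i'$ and $\mu_i\to0$.
After passing to a subsequence, we identify all targets with one $\R^k$.

\step{Step 1}
We describe the limit.
By the Bishop--Gromov inequality, unit balls in $M_i$ have a uniform lower volume bound.
We may therefore assume that $(M_i,p_i)$ converges to an $n$-dimensional Alexandrov space $(Z,p)$ of nonnegative curvature, and that $f_i$ converges to a $1$-Lipschitz map $P:Z\to\R^k$.
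Composing the approximations with $h_i$, we see that $(M_i',h_i(p_i))$ and $f_i'$ have the same limits.

The integral curve through $p_i$ of the gradient of the $a$-th component of $f_i$ subconverges to a curve of speed at most one.
Along it, $P_a$ increases at unit rate and the other components of $P$ are constant.
This curve is therefore a line.
The $1$-Lipschitz function $P_a$ lies between the two normalized Busemann functions of the line, which coincide by the splitting theorem.
Applying this to each $a$ in turn, we get
\[Z=\R^k\times Y,\qquad p=(0,q),\]
with $P$ the first projection.

\step{Step 2}
We find embeddings $\Theta_i:B(p,10R)\to M_i$, $o(1)$-close to the approximations, such that
\begin{equation}\label{eq:straight}
f_i\circ\Theta_i=P.
\end{equation}
For $k=0$ this is Theorem \ref{thm:per}.
Otherwise, choose a basis $e_1,\dots,e_k$ of $\R^k$ consisting of unit vectors with pairwise negative inner products.
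Put $L=100R$ and
\[A_a=\{\langle P,e_a\rangle=-L\}\cap\bar B(p,3L),\]
and take compact sets $A_a^i\subset M_i$ converging to $A_a$.
On $B(p,20R)$ we have $\dist_{A_a}=\langle P,e_a\rangle+L$, and the only direction to $A_a$ is $-e_a$.
Thus Theorem \ref{thm:per} applies.
If we define $g_i$ by
\[\langle g_i,e_a\rangle=\dist_{A_a^i}-L\qquad(1\le a\le k),\]
it gives embeddings $\theta_i$ of $B(p,10R)$ with $g_i\circ\theta_i=P$.

On $B(p_i,15R)$, clearly $|g_i-f_i|=o(1)$.
Consider a shortest path from a point $y$ of this ball to $A_a^i$.
Its length is at least $L/2$, and the function $\langle f_i,e_a\rangle$ decreases along it by this length, up to $o(1)$.
Since $f_i$ is $\mu_i$-split, the initial derivative is $-1+o(1)$, while $|\nabla\langle f_i,e_a\rangle|=1+o(1)$.
So the initial direction is $o(1)$-close to $-\nabla\langle f_i,e_a\rangle(y)$.
It follows that $\|dg_i-df_i\|=o(1)$ almost everywhere, uniformly on the ball.
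Lemma \ref{lem:moser} gives embeddings $\psi_i$ of $B(p_i,11R)$, $o(1)$-close to the inclusion, with $f_i\circ\psi_i=g_i$.
Then $\Theta_i=\psi_i\circ\theta_i$ satisfies \eqref{eq:straight}.

In the same way we obtain $\Theta_i':B(p,10R)\to M_i'$ with $f_i'\circ\Theta_i'=P$.
Note that $\Theta_i$ identifies $B(q,10R)\subset Y$ with an open subset of the smooth manifold $f_i^{-1}(0)$.
Hence this ball is a topological manifold without boundary.

\step{Step 3}
For large $i$, the map $\Theta_i'\circ\Theta_i^{-1}$ is an $\eta$-small fibered embedding of $B(p_i,R)$.
This settles the case where $\Delta$ is a point.

Otherwise, let $\phi_s$ be the given family for the $i$-th pair.
The embeddings $\Theta_i'^{-1}\circ\phi_s\circ\Theta_i$ are defined on $B(p,3R)$, preserve $P$, and are $o(1)$-close to the inclusion, uniformly in $s$.
On $\{|w|<2R\}\times B(q,2R)$ they have the form
\[(w,y)\mapsto(w,\xi_{s,w}(y)).\]
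Apply Theorem \ref{thm:EK} with $U=B(q,2R)$ and $C=\bar B(q,3R/2)$ to all the $\xi_{s,w}$ at once.
For large $i$, we get a deformation of the family to the inclusion on $B(p,3R/2)$, through maps that preserve $P$ and are $\eta/2$-close to the inclusion.
These maps are continuous and injective, hence embeddings by invariance of domain.
View $\Delta$ as the cone over $\partial\Delta$, and compose with $\Theta_i^{-1}$ and $\Theta_i'$.
We obtain the required extension on $B(p_i,R)$, which is a contradiction.
\end{proof}

\section{Nested families of split maps}\label{sec:split}

Strainers at neighboring points may span quite different subspaces, and there is in general no continuous choice of an $(n-3)$-plane among them.
We therefore let the rank vary.

\begin{prop}\label{prop:split}
Given $n\ge5$ and $\mu>0$, there is $\delta>0$ with the following property.
Let $h:M\to M'$ be a homeomorphism between members of $\mathcal M(n,D,v)$ with $\dis h\le\delta^2\ell$, where $0<\ell\le1$.
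Let $K\subset\mathcal R_M(\delta,\ell)$ be compact, and multiply all distances by $(\delta\ell)^{-1}$.
Then $K$ is covered by relatively open sets $O_{n-3},\dots,O_n$, and there are
\begin{enumerate}
\item subbundles $E^k\subset TM|_{\bar O_k}$ of rank $k$;
\item $\mu$-pairs $(f_x^k,f_x'^k)$ centered at $x\in\bar O_k$, with values in $E_x^k$, depending continuously on $x$ in the $C^\infty$ topology.
\end{enumerate}
If $x\in\bar O_k\cap\bar O_l$ and $k<l$, then $E_x^k\subset E_x^l$, and $(f_x^k,f_x'^k)$ is the orthogonal projection of $(f_x^l,f_x'^l)$ to $E_x^k$.
\end{prop}

\begin{proof}
After rescaling, the curvature is $\ge-\delta^2$, the strainers have length $>1/\delta$, and $\dis h\le\delta$.
We write $\tau(\delta)$ for quantities whose absolute value is bounded by a function of $\delta$, $n$, and $\mu$ that tends to zero with $\delta$.

Take a maximal $1$-separated subset of $K$ and an $(n-3,\delta)$-strainer at each of its points.
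List all pairs of all these strainers as $(a_j,b_j)$, and let $p_j$ be the point at which the $j$-th pair was chosen.
Put $L=2/\mu+3$ and $L_1=\delta^{-1/2}$.

\step{Step 1}
We smooth the distance functions.
On $B(p_j,6L_1)$ we still have $\tilde\angle a_jyb_j=\pi+\tau(\delta)$, because $L_1\delta\to0$.
Thus every direction from $y$ to $a_j$ is almost opposite to every direction to $b_j$, and $\Uparrow_y^{a_j}$ has diameter $\tau(\delta)$.
Mollification gives a smooth function $u_j$ on $B(p_j,5L_1)$ such that
\[|u_j-\dist_{a_j}|<\delta,\qquad|\nabla u_j(y)+\xi|=\tau(\delta)\quad\text{for all }\xi\in\Uparrow_y^{a_j}.\]
The pair $(h(a_j),h(b_j))$ gives in the same way a function $u_j'$ on $B(h(p_j),5L_1)$, and
\begin{equation}\label{eq:close}
u_j'\circ h-u_j=\tau(\delta).
\end{equation}

\begin{clm}\label{clm:u}
The following hold.
\begin{enumerate}
\item Along a unit-speed shortest path in its domain, the derivative of $u_j$ or $u_j'$ oscillates by $\tau(\delta)$.
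\item If $|p_jp_l|\le4$, there is a constant $c_{jl}$ such that
\[\langle\nabla u_j,\nabla u_l\rangle=c_{jl}+\tau(\delta),\qquad\langle\nabla u_j',\nabla u_l'\rangle=c_{jl}+\tau(\delta)\]
on $B(p_l,L)$ and on $B(h(p_l),L)$, respectively.
\item The matrix $(c_{jl})$ of the $n-3$ pairs of a single strainer differs from the identity by $\tau(\delta)$.
\end{enumerate}
\end{clm}

\begin{proof}
Both $\dist_{a_j}$ and $\dist_{b_j}$ are $3\delta$-concave on the ball.
Along a path of length at most $10L_1$, their derivatives can therefore increase by at most $30\sqrt\delta$.
The sum of the two derivatives is $\tau(\delta)$, so neither can decrease by more than $\tau(\delta)$.
The same applies in $M'$, and (1) follows.

For (2), let $q$ be the point at distance $L_1$ from $p_l$ on a shortest path to $a_l$.
Let $y\in B(p_l,L)$ and $\xi\in\Uparrow_y^q$.
Up to errors bounded in terms of $L$, both $|yq|$ and $u_l(y)-u_l(q)$ equal $L_1$.
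By (1), $du_l(\xi)=-1+\tau(\delta)$, so $|\xi+\nabla u_l(y)|=\tau(\delta)$.
Applying (1) to $u_j$, we get
\[\langle\nabla u_j,\nabla u_l\rangle(y)=\frac{u_j(y)-u_j(q)}{|yq|}+\tau(\delta)=\frac{|a_jp_l|-|a_jq|}{L_1}+\tau(\delta).\]
The last fraction is independent of $y$; call it $c_{jl}$.
The same computation in $M'$, with $h(q)$ in place of $q$, gives the same constant.
Finally, (3) follows from the definition of a strainer by evaluating at its base point.
\end{proof}

\step{Step 2}
We define the bundles.
Choose smooth functions $\chi_j:M\to[0,1]$ equal to $1$ on $B(p_j,1)$ and supported in $B(p_j,2)$.
By the Bishop--Gromov inequality, the number of $j$ with $\chi_j(x)\neq0$ is bounded in terms of $n$.
For $x\in K$, consider the nonnegative symmetric endomorphism
\[A_x=\sum_j\chi_j(x)\,\nabla u_j(x)\otimes\nabla u_j(x)\]
of $T_xM$.
Let $\lambda_1\ge\dots\ge\lambda_n$ be its eigenvalues and put $\lambda_{n+1}=0$.
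At each $x\in K$, we have $\chi_j(x)=1$ for all pairs of at least one strainer.
By Claim \ref{clm:u}, it follows that $\lambda_{n-3}>1/2$ when $\delta$ is small.
Hence the four sets
\[O_k=\{x\in K\mid\lambda_k-\lambda_{k+1}>1/8\},\qquad n-3\le k\le n,\]
cover $K$.
For $x\in\bar O_k$, let $E_x^k$ be the sum of the eigenspaces for $\lambda_1,\dots,\lambda_k$, and let $Q_x^k$ be the orthogonal projection onto it.
The gap makes $E^k$ a continuous bundle, and these bundles are nested.

\step{Step 3}
Since $A_x\ge1/8$ on $E_x^k$, the vectors
\[w_j^k(x)=\chi_j(x)\,(A_x|_{E_x^k})^{-1}Q_x^k\nabla u_j(x)\in E_x^k\]
have norm at most $9$.
We define
\begin{align*}
f_x^k(y)&=\sum_j\bigl(u_j(y)-u_j(x)\bigr)\,w_j^k(x),\\
f_x'^k(y')&=\sum_j\bigl(u_j'(y')-u_j'(h(x))\bigr)\,w_j^k(x).
\end{align*}
These formulas make sense on the balls of radius $2/\mu$ around $x$ and $h(x)$, and they are continuous in $x$.
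At the point $x$, the differential of $f_x^k$ is $Q_x^k$, so $df_x^k(df_x^k)^*$ is the identity there.
At any other point,
\[df_x^k(df_x^k)^*=\sum_{j,l}\langle\nabla u_j,\nabla u_l\rangle\,w_j^k(x)\otimes w_l^k(x),\]
and the same formula holds with primes on $f$ and $u$.
The number of nonzero terms is bounded in terms of $n$.
So Claim \ref{clm:u} and \eqref{eq:close} show that $(f_x^k,f_x'^k)$ is a $\mu$-pair for small $\delta$.
If $k<l$, then $w_j^k=Q^kw_j^l$, because $Q^k$ commutes with $A$.
This proves the last assertion.
\end{proof}

\section{Linearization of germs}\label{sec:lin}

We can now prove the key theorem.

\begin{thm}\label{thm:key}
For $n\ge5$ and $D,v>0$, there is $\delta>0$ with the following property.
Let $0<\ell\le1$ and let $h:M\to M'$ be a homeomorphism between members of $\mathcal M(n,D,v)$ with $\dis h\le\delta^2\ell$.
Then $\sigma(h)$ vanishes on every compact subset of $\mathcal R_M(\delta,\ell)$.
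\end{thm}

\begin{proof}
\step{Step 1}
We choose the constants.
Put $R_{n+1}=\eta_{n+1}=1$.
For $d=n+1,n,\dots,0$ in turn, let $\mu_d$ be the constant of Proposition \ref{prop:fib} for the radius $R_d+1$ and the accuracy $\eta_d/2$, and put
\[R_{d-1}=4R_d+5,\qquad\eta_{d-1}=\min\{\eta_d,\mu_d/2\}.\]
Fix $\mu\le\min_d\mu_d$ with $1/\mu>R_{-1}+10$.
Let $\delta$ be given by Proposition \ref{prop:split} for this $\mu$.
All these numbers depend only on $n$, $D$, and $v$.

Enlarging the given compact set, we may assume that it is a compact polyhedron $K\subset\mathcal R_M(\delta,\ell)$.
We rescale and apply Proposition \ref{prop:split}.
Take a subdivision of $K$ so fine that every closed simplex $c$ lies in some $O_k$, and let $k(c)$ be the largest such $k$.
The subdivision will be required to be finer still in Step 2; its mesh may depend on $M$, $M'$, and $h$.

For $x\in c$, call an embedding \textit{$c$-fibered at $x$} if it is fibered for the pair $(f_x^{k(c)},f_x'^{k(c)})$.
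If $c'$ is a face of $c$, then $k(c')\ge k(c)$.
The pairs are nested, so
\begin{equation}\label{eq:face}
c'\text{-fibered at }x\in c'\quad\Longrightarrow\quad c\text{-fibered at }x.
\end{equation}

\step{Step 2}
We deform $h$ to a fibered family.

\begin{clm}\label{clm:select}
There is a continuous family of embeddings
\[\phi_{x,t}:B(x,1)\to M',\qquad(x,t)\in K\times[0,1],\]
such that $\phi_{x,1}=h$, and $\phi_{x,0}$ is $c$-fibered at $x$ whenever $x\in c$.
\end{clm}

\begin{proof}
Give $K\times[0,1]$ the product cell structure.
By induction on $d$, we construct over its $d$-skeleton a family with the stated properties that consists of $\eta_d$-small embeddings of $B(x,R_d)$.
The case $d=-1$ is empty, and the case $d=n+1$ is the claim.
Let $\Delta$ be a $d$-cell.
If $\Delta=c\times\{1\}$, we take $h$.

Suppose that $\Delta=c\times\{0\}$.
Put $k=k(c)$ and choose $p\in c$.
The pairs depend uniformly continuously on $x$ in the compact set $\bar O_k$.
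So, if the subdivision is fine, a trivialization of $E^k$ over $c$ makes $f_x^k$ and $f_x'^k$ as $C^1$-close as we wish to $f_p^k$ and $f_p'^k$ on the balls of radius $R_{-1}+7$.
Lemma \ref{lem:moser} gives embeddings $\psi_x$ and $\psi_x'$ of the balls of radius $R_{-1}+5$ around $p$ and $h(p)$, continuous in $x\in c$, such that
\[f_p^k\circ\psi_x=f_x^k,\qquad f_p'^k\circ\psi_x'=f_x'^k.\]
An embedding $\phi$ is $c$-fibered at $x$ if and only if $\psi_x'\circ\phi\circ\psi_x^{-1}$ is $c$-fibered at $p$.
The maps $\psi_x,\psi_x'$ are as close to the identity as we wish, and $h$ is uniformly continuous.
We may thus assume that conjugation, in either direction, changes the distance from $h$ by less than $\eta_{-1}/2$, and that moving the center and conjugating together cost less than $1$ in the radius of the domain.

By \eqref{eq:face}, the family already defined over $\partial c$ is $c$-fibered.
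Its conjugate is a family of $\mu_d$-small fibered embeddings of $B(p,4(R_d+1))$ for the single pair centered at $p$.
Proposition \ref{prop:fib} extends the restrictions to $B(p,R_d+1)$ over $c$, by $\eta_d/2$-small fibered embeddings.
Conjugating back and restricting to $B(x,R_d)$ gives the required extension.

Finally, suppose that $\Delta=c\times[0,1]$.
No fibering condition is imposed in the interior of this cell.
We choose $p\in c$ and apply Proposition \ref{prop:fib} to the pair with $E=0$, without any conjugation.
\end{proof}

\step{Step 3}
Write $\phi_x=\phi_{x,0}$ and $g(x)=\phi_x(x)$.
We deform the germ family $\phi_x$ to a smooth one by induction over the simplices of $K$.
During the deformation, the germ at $x$ will send $x$ to $g(x)$, and will remain $c$-fibered at $x$ whenever $x\in c$.

Assume that the deformation has been constructed over $\partial c$, and put $k=k(c)$.
By \eqref{eq:face} it consists of $c$-fibered germs.
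For $x\in c$ we have
\[f_x'^k(g(x))=f_x^k(x)=0.\]
The bundle $E^k$ and the kernels of $df_x^k$ at $x$ and of $df_x'^k$ at $g(x)$ are trivial over $c$.
We complete $f_x^k$ and $f_x'^k$ to charts by adding the components of $\exp_x^{-1}$ and $\exp_{g(x)}^{-1}$ along these kernels.
This gives germs of smooth charts
\[(M,x)\to(\R^k\times\R^{n-k},0),\qquad(M',g(x))\to(\R^k\times\R^{n-k},0),\]
continuous in $x\in c$, in which the $c$-fibered germs are exactly those preserving the projection to $\R^k$.

The original family over $c$ and the deformation over $\partial c$ together form a family over the cell $(c\times\{0\})\cup(\partial c\times[0,1])$.
It is smooth over the boundary $\partial c\times\{1\}$ of this cell.
Since $n-k\le3$, Lemma \ref{lem:three} extends it over $c\times[0,1]$, through $c$-fibered germs, so that it is smooth over $c\times\{1\}$.
This completes the induction.

By Steps 2 and 3, the germ family of $h$ over $K$ is homotopic to a smooth one.
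Lemma \ref{lem:germ} now gives $\sigma(h)|_K=0$.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

Throughout this section $\delta_0$ is the constant of Theorem \ref{thm:key}.

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Put $\delta=\delta_0/2$.
We may assume $\ell\le1$.
The closure of $\mathcal R_M(\delta,\ell)$ is a compact subset of $\mathcal R_M(\delta_0,\ell/2)$.
For small $\epsilon$, Corollary \ref{cor:per} gives a homeomorphism $h$ that is $\eta/2$-close to the given approximation and has $\dis h\le\delta_0^2\ell/2$.
By Theorem \ref{thm:key}, $\sigma(h)$ vanishes on $\mathcal R_M(\delta,\ell)$.
Now apply Theorem \ref{thm:KS}(1).
\end{proof}

\begin{prop}\label{prop:kappa}
For $n\ge5$ and $D,v>0$, there is $\epsilon_0>0$ such that every homeomorphism $h$ between members of $\mathcal M(n,D,v)$ with $\dis h<\epsilon_0$ satisfies $\kappa(h)=0$.
\end{prop}

\begin{proof}
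Otherwise there are homeomorphisms $h_i:M_i\to M_i'$ with $\dis h_i\to0$ and $\kappa(h_i)\neq0$.
We may assume that $M_i$ converges to an Alexandrov space $X$ of dimension $n$.
Theorem \ref{thm:per} gives homeomorphisms $\theta_i:X\to M_i$ that are $o(1)$-approximations.
In particular, $X$ is a closed topological manifold.

Put $S=S_{\delta_0}(X)$.
By \eqref{eq:dim}, the covering dimension of $S$ is at most $n-4$.
Alexander duality gives
\[H_3(X,X\setminus S;\Z_2)\cong\check H^{n-3}(S;\Z_2)=0.\]
Thus $H_3(X\setminus S;\Z_2)\to H_3(X;\Z_2)$ is onto.
The target is finite, so there is a compact set $C\subset X\setminus S$ that carries every class of $H_3(X;\Z_2)$.

Choose $\ell$ for $C$ as in \eqref{eq:lift}.
For large $i$, we have $\theta_i(C)\subset\mathcal R_{M_i}(\delta_0,\ell)$ and $\dis h_i\le\delta_0^2\ell$.
By Theorem \ref{thm:key}, $\sigma(h_i)$ vanishes on $\theta_i(C)$, and so does $\kappa(h_i)$.
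Then $\kappa(h_i)$ pairs trivially with all of $H_3(M_i;\Z_2)$.
Hence $\kappa(h_i)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $n\le3$, use Corollary \ref{cor:per} and the classical approximation of homeomorphisms by PL homeomorphisms and by diffeomorphisms (\cite{Mo}, \cite{Mu}).

Let $n\ge5$.
For small $\epsilon$, the given approximation is $\eta/2$-close to a homeomorphism $h$ with $\dis h<\epsilon_0$.
By Proposition \ref{prop:kappa}, $\kappa(h)=0$, and Theorem \ref{thm:KS}(2) gives the PL homeomorphism.
Moreover, $\sigma(h)$ then lifts to $[M,\PL/\Or]$.
If $n\le6$, this set is trivial by Theorem \ref{thm:KS}(3).
So $\sigma(h)=0$, and Theorem \ref{thm:KS}(1) with $U=M$ gives the diffeomorphism.
\end{proof}

Corollary \ref{cor:main} is immediate from Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:limit}]
Take homeomorphisms $\theta_i:X\to M_i$ that are $o(1)$-close to the approximations, and put $h_{ij}=\theta_j\circ\theta_i^{-1}$.
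Then $\dis h_{ij}\to0$ as $i,j\to\infty$.

(1) Fix $i_0$ such that $\kappa(h_{ij})=0$ for all $i,j\ge i_0$, and pull back the PL structure of $M_{i_0}$ to $X$ by $\theta_{i_0}$.
By Theorem \ref{thm:KS}(2), each $\theta_i$ with $i\ge i_0$ is a uniform limit of PL homeomorphisms.
Let $N_i\to X$ be another sequence as in the statement, with stability homeomorphisms $\theta_i'$.
By continuity of volume \cite[10.8]{BGP}, after one rescaling the $M_i$ and $N_i$ lie in a common class $\mathcal M(n,D',v')$ for large $i$.
Proposition \ref{prop:kappa} shows that $\theta_i'\circ\theta_i^{-1}$ is a uniform limit of PL homeomorphisms for large $i$, and hence so is $\theta_i'$.
Two PL structures with the stated property are related by PL homeomorphisms arbitrarily close to the identity of $X$.
These are isotopic to the identity by Theorem \ref{thm:EK}.

(2) Here $S_{\delta_0}(X)$ is empty.
Apply \eqref{eq:lift} with $C=X$ and Theorem \ref{thm:key} to get $\sigma(h_{ij})=0$ for large $i,j$.
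Then use Theorem \ref{thm:KS}(1).

(3) If $S_{\delta_0}(X)$ is finite, it lies in the interior of a locally flat closed $n$-disk in $X$.
By \eqref{eq:lift} and Theorem \ref{thm:key}, for large $i,j$ the class $\sigma(h_{ij})$ vanishes on the complement of the corresponding open disk in $M_i$.
If $n=7$, the same is true because $\sigma(h_{ij})$ lifts to the $6$-connected space $\PL/\Or$.
In both cases $\sigma(h_{ij})$ is pulled back from $\pi_n(\TOP/\Or)$ by the map $M_i\to S^n$ that collapses this complement.
That group is the group of homotopy $n$-spheres, and it acts on smoothings by connected sum \cite[Essays IV, V]{KS}.
\end{proof}

\begin{thebibliography}{GPW}

\bibitem[BGP]{BGP} Yu. Burago, M. Gromov, and G. Perelman, \textit{A. D. Alexandrov spaces with curvature bounded below}, Russian Math. Surveys \textbf{47} (1992), no. 2, 1--58.

\bibitem[DH]{DH} E. Dyer and M.-E. Hamstrom, \textit{Completely regular mappings}, Fund. Math. \textbf{45} (1958), 103--118.

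\bibitem[EK]{EK} R. D. Edwards and R. C. Kirby, \textit{Deformations of spaces of imbeddings}, Ann. of Math. \textbf{93} (1971), 63--88.

\bibitem[F]{F} L. Flower, \textit{On the uniqueness of Ricci flows from certain Alexandrov spaces}, arXiv:2610.03129.

\bibitem[FMY]{FMY} T. Fujioka, A. Mitsuishi, and T. Yamaguchi, \textit{Lipschitz homotopy convergence of Alexandrov spaces II}, arXiv preprint, 2023.

\bibitem[GQ]{GQ} J. Ge and C. Qian, \textit{Collapse to nonsmoothable manifolds under lower sectional and positive Ricci curvature bounds}, arXiv:2610.05117.

\bibitem[GPW]{GPW} K. Grove, P. Petersen, and J.-Y. Wu, \textit{Geometric finiteness theorems via controlled topology}, Invent. Math. \textbf{99} (1990), 205--213; erratum, \textbf{104} (1991), 221--222.

\bibitem[GW]{GW} K. Grove and F. Wilhelm, \textit{Metric constraints on exotic spheres via Alexandrov geometry}, J. Reine Angew. Math. \textbf{487} (1997), 201--217.

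\bibitem[GZ]{GZ} K. Grove and W. Ziller, \textit{Curvature and symmetry of Milnor spheres}, Ann. of Math. \textbf{152} (2000), 331--367.

\bibitem[H]{H} A. Hatcher, \textit{A proof of the Smale conjecture, $\mathrm{Diff}(S^3)\simeq\Or(4)$}, Ann. of Math. \textbf{117} (1983), 553--607.

\bibitem[K]{K} V. Kapovitch, \textit{Perelman's stability theorem}, Surveys in Differential Geometry XI, International Press, 2007, 103--136.

\bibitem[KS]{KS} R. C. Kirby and L. C. Siebenmann, \textit{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton University Press, 1977.

\bibitem[Ki]{Ki} J. M. Kister, \textit{Microbundles are fibre bundles}, Ann. of Math. \textbf{80} (1964), 190--199.

\bibitem[KMS]{KMS} K. Kuwae, Y. Machigashira, and T. Shioya, \textit{Sobolev spaces, Laplacian, and heat kernel on Alexandrov spaces}, Math. Z. \textbf{238} (2001), 269--316.

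\bibitem[Mo]{Mo} E. E. Moise, \textit{Geometric topology in dimensions 2 and 3}, Graduate Texts in Math. 47, Springer, 1977.

\bibitem[Mu]{Mu} J. Munkres, \textit{Obstructions to the smoothing of piecewise-differentiable homeomorphisms}, Ann. of Math. \textbf{72} (1960), 521--554.

\bibitem[P]{Per} G. Perelman, \textit{Alexandrov's spaces with curvatures bounded from below II}, preprint, 1991.

\bibitem[PW1]{PW:three} C. Pro and F. Wilhelm, \textit{Diffeomorphism stability and codimension three}, J. Geom. Anal. \textbf{31} (2021).

\bibitem[PW2]{PW:four} C. Pro and F. Wilhelm, \textit{Stability, finiteness and dimension four}, arXiv preprint, 2020.

\bibitem[S]{S} D. Sullivan, \textit{Hyperbolic geometry and homeomorphisms}, Geometric Topology (Athens, Ga., 1977), Academic Press, 1979, 543--555.

\bibitem[W]{W} B. Wilking, \textit{Nonnegatively and positively curved manifolds}, Surveys in Differential Geometry XI, International Press, 2007, 25--62.

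\bibitem[Y]{Y} T. Yamaguchi, \textit{Collapsing and pinching under a lower curvature bound}, Ann. of Math. \textbf{133} (1991), 317--357.

\end{thebibliography}

\end{document}
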